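\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Riley}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\sltwo}{\mathfrak{sl}(2,\CC)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The boundary of the Riley slice has dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30F40, 57K32}

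\begin{abstract}
We prove that the Riley slice of groups generated by two parabolic
transformations is a H\"older domain, and that the same is true of the Maskit
slice and of every Bers slice of punctured torus groups.
Hence the boundaries of these slices have zero area and dimension less than two.
It follows that the parameters outside the Riley slice which give discrete
groups form a set of Hausdorff dimension less than two.
\end{abstract}
\maketitle

\section{Introduction}

Let $\omega$ be a nonzero complex number, and let $G_\omega$ be the subgroup of
$\mathrm{PSL}(2,\CC)$ generated by
\[
a=\begin{pmatrix}1&1\\0&1\end{pmatrix}
\quad\text{and}\quad
b=\begin{pmatrix}1&0\\ \omega&1\end{pmatrix}.
\]
The {\it Riley slice} $\Riley$ consists of those $\omega$ for which $G_\omega$
is a free Kleinian group whose conformal boundary is a $4$-punctured sphere
\cite{KS}. The other discrete groups $G_\omega$ are of two kinds.
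The non-free ones are the hyperbolic $2$-bridge link groups and the Heckoid
groups \cite{AOPSY}, a countable family which Lee and Sakuma studied by means
of simple loops on $2$-bridge spheres \cite{LS1,LS2}.
The free ones make up the fractal curve $\partial\Riley$ \cite{OM}.

Our aim is to decide whether this curve has zero area and whether its dimension
is less than two. The same questions arise for two other classical slices,
the Maskit slice $\mathcal M$ and the Bers slices of punctured torus groups
(see \cite{McMullen,Minsky,MSW}), and we treat them together.
A simply connected domain in the Riemann sphere is a {\it H\"older domain} if
its Riemann map from the unit disk is H\"older continuous.
The Maskit slice is a domain in the upper half-plane invariant under
$\mu\mapsto\mu+2$, so we pass to its quotient.

\begin{maintheorem}
\label{thm:main}
Let $U$ be $\Riley\cup\{\infty\}$, or
$\{e^{\pi i\mu}\mid\mu\in\mathcal M\}\cup\{0\}$, or a Bers slice of
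punctured torus groups.
\begin{enumerate}
\item $U$ is a H\"older domain.
\item $\partial U$ has upper Minkowski dimension less than $2$, and so has zero
area. Moreover, it is conformally removable.
\item The set of $\omega\notin\Riley$ for which $G_\omega$ is discrete has
Hausdorff dimension less than $2$.
\end{enumerate}
\end{maintheorem}

Minsky \cite{Minsky} proved that the boundaries of the Maskit and Bers slices
are Jordan curves parametrized by ending laminations, and Ohshika and Miyachi
\cite{OM} did the same for the Riley slice. Assertion (1) is a quantitative form
of these theorems: the group depends H\"older continuously on the slope of its
ending lamination. The theory of quasidisks does not apply, because of the cusps
found by Miyachi \cite{Miyachi}. Computer pictures suggest a dimension not much
larger than $1$, but we know of no earlier upper bound smaller than $2$.
Assertion (2) contrasts with Shishikura's theorem \cite{Shishikura} that the
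boundary of the Mandelbrot set has dimension $2$.
We do not obtain a numerical value for our bound.

The proof rests on an inflexibility estimate: the effect on the group of a unit
change of the conformal boundary decays exponentially with Teichm\"uller
distance. Inflexibility was discovered by McMullen \cite{McMullen}.
Brock and Bromberg \cite{BB1,BB2} extended it to manifolds with short geodesics
by the $L^2$ methods of Hodgson and Kerckhoff \cite{HK}, and we use the same
Weitzenb\"ock inequality. Their estimates decay with the depth in the convex
core, or with distances which stay bounded under high powers of a Dehn twist.
A H\"older bound requires a further gain from each such power.
We obtain it by estimating Goldman's symplectic form on surfaces which are
joined to the short geodesics.

Section~\ref{sec:lemmas} contains the lemmas leading to this estimate,
which is Proposition~\ref{prop:decay}. We deduce assertion (1) in
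Section~\ref{sec:holder}, and assertions (2) and (3) in
Section~\ref{sec:dimension}.

\section{Technical Lemmas}
\label{sec:lemmas}

We begin with standard facts, for which see \cite{ASWY,Bowditch,KS,Minsky}.
The once-punctured torus $T$ and the $4$-punctured sphere $S$ both cover the
$(2,2,2,\infty)$-orbifold $O$. For $s\in\QQ\cup\{\infty\}$, let
$\beta_s\subset T$ and $\alpha_s\subset S$ be the simple loops of slope $s$.
Then $\alpha_s=\beta_s^2$ in $\pi_1(O)$.
A {\it Markoff map} is a function $\phi:\QQ\cup\{\infty\}\to\CC$ whose values
$(x,y,z)$ and $(x,y,z')$ on any two adjacent Farey triangles satisfy
\[
x^2+y^2+z^2=xyz\quad\text{and}\quad z+z'=xy.
\]
A nonzero Markoff map determines, up to conjugacy, a representation
$\rho:\pi_1(O)\to\mathrm{PSL}(2,\CC)$ which sends a peripheral generator to $a$
and satisfies $\tr\rho(\beta_s)=\pm\phi(s)$. If $\phi(s)\ne0$, then the group of
each twice-punctured disk bounded by $\alpha_s$ is sent to a conjugate of
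$G_{\pm\phi(s)^2}$. We use upper half-space coordinates $(z,t)$ on $\HH^3$.

Each slice comes from a family $\phi=\phi_\tau$ depending holomorphically on
a point $\tau$ of the upper half-plane $\HH^2$. The group
$\Gamma=\rho(\pi_1(S))$ is torsion-free and geometrically finite, and
$\rho(\alpha_s)$ is loxodromic for every $s\in\QQ$.
One component of the conformal boundary of $N=\HH^3/\Gamma$, called the
{\it upper} one, is the sphere $(\CC/(\ZZ+\tau\ZZ))/\pm1$ punctured at its four
branch points. On it $\alpha_{p/q}$ has direction $q\tau-p$.
The slice is the image of a holomorphic function $f(\tau)$, as follows.
\begin{itemize}
\item For the Riley slice, $\phi(\infty)=0$, $f=\pm\phi(0)^2$ and
$\Gamma=G_{f(\tau)}$. The manifold $N$ is the complement of a trivial
$2$-string tangle in an open ball. As a function of $e^{\pi i\tau}$, $f$ is a
Riemann map of $U$.
\item For the Maskit slice, $\rho$ is faithful, $\phi(\infty)=2$ and
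$f=\pm i\phi(0)$. The lower conformal boundary consists of two thrice-punctured
spheres. As a function of $e^{2\pi i\tau}$, $e^{\pi if}$ is a Riemann map of $U$.
\item For a Bers slice, $\rho$ is quasifuchsian with fixed lower conformal
boundary, and $f:\HH^2\to U$ is the Bers embedding.
\end{itemize}

\begin{theorem}[\cite{Minsky,OM}]
\label{thm:boundary}
The family $\phi_\tau$ extends continuously to $\HH^2\cup\RR$.
In the Riley case, the discrete groups $G_\omega$ freely generated by $a$ and $b$
are those with $\omega\in\overline\Riley=f(\HH^2\cup\RR)$.
If $\lambda$ is irrational, then every parabolic element of $G_{f(\lambda)}$ is
conjugate to a power of $a$ or $b$. If $\lambda$ is rational, then
$\alpha_\lambda$ is parabolic in $G_{f(\lambda)}$, and this group is
geometrically finite with two thrice-punctured spheres as conformal boundary.
\end{theorem}

\begin{convention}
We fix one slice, and let $\tau$ range over
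\[
D=\{\tau\mid |\re\tau|\le1,\ 0<\im\tau\le1/2\}.
\]
By Theorem~\ref{thm:boundary}, $\phi(s)$ is bounded on $D$ for each fixed $s$.
A dot denotes the derivative $(\im\tau)\,d/d\tau$.
The letters $C$, $c$ and $\kappa$ denote positive constants which may change from
line to line. They, and all bounds below, are independent of $\tau$.
We write $l(s)$ for the translation length of $\rho(\alpha_s)$, and put
\[
w(s)=\log\bigl(2+1/l(s)\bigr).
\]
\end{convention}

We use the Margulis lemma in the following form.
\begin{itemize}
\item[(M)] For each $L$ there is $\epsilon>0$ such that, if a nontrivial element
of $\Gamma$ moves a point by less than $\epsilon$, then it commutes with every
element of $\Gamma$ which moves that point by at most $L$.
\end{itemize}

\subsection{Chains of slopes}

\begin{lemma}
\label{lem:basic}
The following hold for every $s=p/q\in\QQ$.
\begin{enumerate}
\item $|\phi(s)|\ge1$.
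\item $l(s)\le4\pi|q\tau-p|^2/\im\tau$.
\item If $|\phi(s)|\le K$, then $|\dot\phi(s)|\le C\,l(s)$, where $C$ depends
only on $K$.
\item If two Farey neighbors $r$ and $r'$ of $s$ are $k$ steps apart around $s$,
then $k\,l(s)\le C\log(2+|\phi(r)|+|\phi(r')|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\phi(s)=\nu+\nu^{-1}$ with $|\nu|>1$, so that $l(s)=4\log|\nu|$.

(1) Apply the Shimizu--Leutbecher lemma to the discrete group $G_{\pm\phi(s)^2}$.

(2) The upper boundary contains an annulus of modulus $\im\tau/(2|q\tau-p|^2)$
with core $\alpha_s$. It lifts to the flat torus
$\CC^*/\langle\rho(\alpha_s)\rangle$ of area $2\pi l(s)$, where its core curves
have length at least $l(s)$. So its modulus is at most $2\pi/l(s)$.

(3) A branch of $\log\nu$ maps $\HH^2$ holomorphically to the right half-plane.
The Schwarz lemma gives $|\dot\nu/\nu|\le\log|\nu|$, and
$\dot\phi(s)=(\nu-\nu^{-1})\dot\nu/\nu$.

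(4) The values of $\phi$ on the successive neighbors of $s$ are
$y_m=A\nu^m+B\nu^{-m}$, where $AB=\phi(s)^2/(\phi(s)^2-4)$.
By (1), $|AB|\ge1/5$. If $m_0\in\RR$ is defined by
$|A||\nu|^{m_0}=|B||\nu|^{-m_0}$, then
\[
|y_m|\ge2|AB|^{1/2}\sinh\bigl(|m-m_0|\,l(s)/4\bigr).
\]
The index $m$ of either $r$ or $r'$ satisfies $|m-m_0|\ge k/2$.
\end{proof}

Two slopes $s,s'\in\QQ$ are said to be {\it related} if $\rho(\alpha_s)$ commutes
with a conjugate of $\rho(\alpha_{s'})$ in $\Gamma$.

\begin{lemma}
\label{lem:related}
If $s$ and $s'$ are related, then $s'\in\pm s+2\ZZ$.
If $\rho(\alpha_s)$ is an $m$-th power in $\Gamma$, then $|m|\le2$.
\end{lemma}

\begin{proof}
This is clear when $\rho$ is faithful. In the Riley case, the unoriented
homotopy class of $\alpha_s$ in $N$ is unchanged by $s\mapsto-s$ and
$s\mapsto s+2$. For $s=p/q\in[0,1]$, it is represented by a cyclically reduced
cyclic word of length $2q$ in $a$ and $b$, whose exponents change sign $2p$ times
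(see \cite[Sections~3 and 4]{LS1}). The ratio of these two numbers is unchanged
by taking powers, and $m$ divides both of them.
\end{proof}

Let $s_*=p/q$ be a slope which minimizes $|q\tau-p|$. Then
$|q\tau-p|^2\le(2/\sqrt3)\im\tau$. Hence $s_*\ne\infty$ and
\begin{equation}
\label{eq:shortest}
|s_*-\tau|^2\le(2/\sqrt3)\im\tau<1.
\end{equation}
By Lemma~\ref{lem:basic}(2), $\phi(s_*)$ is bounded.

\begin{definition}
A {\it $K$-chain} for $\tau$ is a sequence $s_0,s_1,\dots,s_n=s_*$ ($n\ge1$) of
distinct rational numbers in $[-4,4]$ such that consecutive terms are Farey
neighbors and $|\phi(s_j)|\le K$ for all $j$. For $1\le j<n$, we denote by $k_j$
the number of steps from $s_{j-1}$ to $s_{j+1}$ around $s_j$.
\end{definition}

Chains are supplied by Bowditch's theorem \cite[Theorem~1]{Bowditch} that, for
every Markoff map and every $K\ge2$, the set $\{s\mid|\phi(s)|\le K\}$ spans a
connected subgraph of the Farey graph.

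\begin{lemma}
\label{lem:chain}
{\rm(1)} There is $K_0$ such that every $\tau\in D$ has a $K_0$-chain in which
$s_0$ and $s_1$ are integers.

{\rm(2)} Every $K$-chain satisfies
$\log(1/\im\tau)\le C\sum_{j=1}^nw(s_j)$, where $C$ depends only on the slice,
$K$, $s_0$ and $s_1$.
\end{lemma}

\begin{proof}
(1) Let $K_0\ge2$ bound $|\phi(s_*)|$ and $|\phi(m)|$ for the integers $|m|\le3$.
Join $0$ to $s_*$ by a simple edge path on which $|\phi|\le K_0$, and let $s_1$
be its last integral vertex. The remaining vertices lie in an open unit interval
with endpoint $s_1$. Since $|s_*|<2$, we have $|s_1|\le2$.
Discard the vertices before $s_1$, and put $s_0=s_1+1$.

(2) Let $M_j\in\mathrm{PSL}(2,\ZZ)$ send $(s_{j-1},s_j)$ to $(0,\infty)$, and put
$\tau_j=M_j^{-1}(i)$. For $j<n$, Lemma~\ref{lem:basic}(4) gives
$k_j\le C/l(s_j)$. So the hyperbolic distance satisfies
\[
d(\tau_j,\tau_{j+1})=d(i,i+k_j)\le Cw(s_j).
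\]
Put $\tau'=M_n(\tau)$, so that $\im\tau'\ge\sqrt3/2$, and let $m$ be an integer
nearest to $\re\tau'$. By Lemma~\ref{lem:basic}(2), we have
$l(s_n)\le C/\im\tau'$ and $\log(2+|\phi(r)|)\le C\im\tau'$ for $r=M_n^{-1}(m)$.
(The latter also holds if $r=\infty$, since $\phi(\infty)$ is bounded.)
Hence $|m|\,l(s_n)\le C\im\tau'$ by Lemma~\ref{lem:basic}(4).
These inequalities give $|\tau'|\le C/l(s_n)^2$, and so
$d(\tau_n,\tau)=d(i,\tau')\le Cw(s_n)$.
The assertion follows from the triangle inequality, because
$\log(1/\im\tau)\le d(i,\tau)$ and $w\ge\log2$.
\end{proof}

\subsection{Square integrable forms}

Let $E$ be the flat bundle of Killing fields over $N$, with fiber $\sltwo$ and
with its natural Hermitian metric (see \cite{HK}). Unless stated otherwise, forms
are smooth and take values in $E$. We denote the $L^2$ norm by $\|\cdot\|$, and put
$\langle\psi,\zeta\rangle=\int_N\tr(\psi\wedge\zeta)$ for a $1$-form $\psi$ and a
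compactly supported $2$-form $\zeta$.

\begin{lemma}
\label{lem:gap}
On a complete oriented hyperbolic $3$-manifold, every closed square integrable
form $\zeta$ of degree $1$ or $2$ is equal to $d\psi$ for some $\psi$ with
$\|\psi\|\le C\|\zeta\|$, where $C$ is universal.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula of Matsushima and Murakami \cite{MM}
(see \cite[Section~1]{HK}) shows that the Laplacian $\Delta=dd^*+d^*d$ is bounded
below by a universal positive constant on compactly supported $1$-forms.
Since $E$ is self-dual, the Hodge star gives the same bound on $2$-forms.
By completeness, $\Delta$ is essentially self-adjoint, and so has a bounded
inverse. Take $\psi=d^*\Delta^{-1}\zeta$.
\end{proof}

Let $\gamma$ be a closed curve in $N$ which represents $\alpha_s$, and let
$g=\rho(\beta_s)^2\in\mathrm{SL}(2,\CC)$. Then $e=(g-g^{-1})/(4\phi(s))$ is a
parallel section of $E$ along $\gamma$. We call $\int_\gamma\tr(e\,\psi)$ the
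{\it period} of a $1$-form $\psi$ on $\gamma$. It is invariant under homotopies of
$\gamma$ in a region where $\psi$ is closed. Since $\tr g=\phi(s)^2-2$, the period
of a closed form is the derivative of $\phi(s)$ along the corresponding
infinitesimal deformation.

\begin{lemma}
\label{lem:test}
Suppose that $\gamma$ has length at most $L$. There is a closed $2$-form
$\zeta_\gamma$, supported in the closed unit neighborhood of $\gamma$, such that
$\langle\psi,\zeta_\gamma\rangle$ is the period of $\psi$ whenever $\psi$ is closed
near this neighborhood. Moreover, the following hold.
\begin{enumerate}
\item If the injectivity radius along $\gamma$ is at least $\epsilon$, then
$\|\zeta_\gamma\|\le C(L,\epsilon)$.
\item If $\gamma$ is the closed geodesic, then
$\|\zeta_\gamma\|\le C(L)\sqrt{l(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The period defines a closed current $I$. Choose an even function $F$ with $F(0)=1$
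whose Fourier transform is smooth and supported in $[-1,1]$, and put
$\zeta_\gamma=F(\sqrt\Delta)I$. With $F_1(x)=(1-F(x))/x^2$, we have
$I-\zeta_\gamma=dd^*F_1(\sqrt\Delta)I$. By finite propagation speed \cite{CGT},
both operators enlarge supports by at most $1$. This proves the first assertion.

On $\HH^3$, the kernel of $F(\sqrt\Delta)$ is smooth and invariant under
isometries, and so is bounded. The section $e$ is bounded along $\gamma$, because
$g$ has displacement at most $L$ there and $|\phi(s)|\ge1$. Hence
$|\zeta_\gamma|$ at a point of $\HH^3$ is at most a constant times the total
length, with multiplicity, of the lifts of $\gamma$ in the unit ball about that
point. This length is bounded in case (1).

It is also bounded in case (2). Indeed, the geodesic has multiplicity at most $2$
by Lemma~\ref{lem:related}. If $l(s)$ is small, then its distinct lifts are far
apart. Otherwise the injectivity radius along it is bounded below by (M).
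Since the unit neighborhood of the geodesic has volume at most $C\,l(s)$,
we obtain (2).
\end{proof}

For $t_0>2$, let $P\subset N$ be the image of the $\rho(\pi_1(O))$-orbit of the
horoball $\{t>t_0\}$, and put $X=N\setminus P$. By the Shimizu--Leutbecher lemma,
$P$ is a disjoint union of cusp neighborhoods. The manifold $X$ has an {\it upper
end}, facing the upper conformal boundary. In the Riley case it has no other end.
In the other cases it also has a {\it lower end}, which for the Maskit slice
contains the accidental cusp of $\alpha_\infty$.
Let $v\in H^1(N;E)$ be the class of the deformation $(\im\tau)\,d/d\tau$.
The next construction is similar to one in \cite{Bromberg}.

\begin{lemma}
\label{lem:eta}
The class $v$ is represented by a closed $1$-form $\eta$ which vanishes on $P$ and
is square integrable outside every neighborhood of the upper end.
\end{lemma}

\begin{proof}
A cocycle for $v$ defines an affine action of $\Gamma$ on $\sltwo$. The
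representatives of $v$ are the forms $dJ$, where $J:\HH^3\to\sltwo$ is
equivariant, and such maps can be patched by partitions of unity. Parabolic
elements remain parabolic, so each has an affine fixed point. Thus $J$ may be taken
constant on each horoball. This settles the Riley case.

In the other cases, the deformation is induced by a quasiconformal vector field
$\xi$ which is holomorphic over the lower conformal boundary. There we let
$j(z)\in\sltwo$ be the quadratic vector field with the same $2$-jet as $\xi$ at $z$.
The map $j$ is equivariant, and
\[
dj=\tfrac12\,\xi'''(z)\,(z'-z)^2\partial_{z'}\otimes dz.
\]
Define $J$ near the lower boundary by composing $j$ with a smooth equivariant
collar projection. Then $|dJ|=O(t^2)$, while the volume density is $t^{-3}$.
So $dJ$ is square integrable over compact parts of the lower boundary.

Place a lower puncture at $\infty$, with parabolic $z\mapsto z+1$, and take the
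projection to be vertical near it. Up to an element $j_\infty$ of $\sltwo$, the field
$\xi$ is periodic there and decays exponentially as $|\im z|\to\infty$.
Over this puncture, let $J$ pass from $j(z)$ to $j_\infty$ as $t$ goes from $1$ to
$2$, and put $J=j_\infty$ for $t\ge2$. This adds a finite amount to $\|dJ\|^2$.
Each cusp in $P$ has just one lower puncture, and we put $J=j_\infty$ on its horoball.

The accidental cusp has two lower punctures. Their constants are fixed by the same
parabolic, and so differ by a multiple of $\partial_{z'}$. In $\{t\ge2\}$ we
interpolate between them by a function of $\im z$ which varies only on a bounded
interval. The resulting form is bounded and is supported in a set of finite volume.
Now $J$ is defined on $P$ and near the lower end, and we extend it arbitrarily.
\end{proof}

A class in $H^1(S;E)$ is {\it parabolic} if it is trivial near each puncture, or
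equivalently if it has a compactly supported representative. Goldman's form
\cite{Goldman} on parabolic classes is the alternating form
\[
\Theta([\psi],[\psi'])=\int_S\tr(\psi\wedge\psi'),
\]
where at least one of the two representatives has compact support.
For $K'\ge1$, let $\KK$ be the compact set of solutions of $x^2+y^2+z^2=xyz$ with
$1\le|x|,|y|,|z|\le K'$.

\begin{lemma}
\label{lem:pairing}
At each point of $\KK$, the space of parabolic classes is the tangent plane to the
cubic. If $|\cdot|$ denotes the Euclidean norm in $\CC^3$, then
\[
|\Theta(u,u')|\le C\bigl(|dx(u)|\,|u'|+|u|\,|dx(u')|\bigr),
\]
where $C$ depends only on $K'$.
\end{lemma}

\begin{proof}
The image of $\pi_1(S)$ contains two parabolics with different fixed points, so
$H^0(S;E)=0$ and $\dim H^1(S;E)=6$. By duality, the four punctures impose four
independent conditions. Thus the parabolic classes form a plane. The tangent plane
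injects into it, because $x^2-2$, $y^2-2$ and $z^2-2$ are traces of elements of
$\pi_1(S)$ and $xyz\ne0$.

If $dx$ vanished on the tangent plane, then $2y=xz$ and $2z=xy$. This would give
$x^2=4$ and $y^2+z^2=xyz$, contradicting the equation. So locally
$\Theta=dx\wedge\theta$ for a continuous $1$-form $\theta$ on the cubic, and the
inequality follows by compactness.
\end{proof}

\subsection{Barriers}

Fix a $K$-chain. In this subsection, constants may depend on $K$ and $t_0$.
For $1\le j\le n$, let $r_j$ be the mediant of $s_{j-1}$ and $s_j$. The triple
\[
(x,y,z)=(\phi(s_j),\phi(s_{j-1}),\phi(r_j))
\]
lies in $\KK$ for $K'=K^2+2K$.

Fix a compact core $S_0$ of $S$ which is the preimage of a core of $O$.
For each triple in $\KK$, choose a smooth $\pi_1(O)$-equivariant map from the
universal cover of $S$ to $\HH^3$ which takes the cusp of $O$ onto a vertical
half-plane $\{\im z=\text{const},\ t\ge2\}$. By compactness, these maps can be
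chosen uniformly Lipschitz over $S_0$. Applying this to the above triple and changing
the marking, we obtain a proper map
\[
h_j:S\to N
\]
which induces $\rho$. The set $h_j(S_0)$ has bounded diameter, and $\alpha_{s_j}$,
$\alpha_{s_{j-1}}$ and $\alpha_{r_j}$ are sent to curves of bounded length in it.
By (M), the injectivity radius is bounded below on $h_j(S_0)$.
Choose a point $p_j$ in this set.

Let $\gamma_j$ be the closed geodesic which represents $\alpha_{s_j}$, and let
$A_j$ be the annulus swept out by the perpendiculars from $h_j(\alpha_{s_j})$ to
$\gamma_j$. The displacement of $\rho(\alpha_{s_j})$ decreases along these
perpendiculars. So by (M) we may take $t_0$ large enough, independently of $\tau$ and
$j$, that the closed unit neighborhood of $h_j(S_0)\cup A_j$ misses $\overline P$.
The {\it barrier} $W_j$ is the union of this neighborhood and $h_j(S)\cap X$.
It is a compact connected subset of $X$, with the following properties.
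\begin{itemize}
\item[(B1)] Each $p\in W_j$ lies on a loop of length at most $Ce^{-d(p,p_j)}$ which
is freely homotopic to $\alpha_{s_j}$.
\item[(B2)] $W_j$ lies within a bounded distance of the convex core. In the Maskit
case, it misses a neighborhood of definite size of the accidental cusp.
These bounds do not depend on $t_0$.
\end{itemize}
To see (B1), recall that a loxodromic of complex length $l+i\vartheta$ moves a point
at distance $r$ from its axis by a distance $\delta$, where
\[
\sinh^2(\delta/2)=\sinh^2(l/2)\cosh^2r+\sin^2(\vartheta/2)\sinh^2r.
\]
Moving toward the axis by a distance $r'$ thus multiplies $\sinh(\delta/2)$ by at
most $2e^{-r'}$. This proves (B1) on $A_j$, and all of $W_j$ is within a bounded
distance of $A_j$. For (B2), compactness of $\KK$ shows that $h_j(S_0)$ is within a
bounded distance of a geodesic joining two parabolic fixed points. The
perpendiculars and the vertical rays then stay within a bounded distance of the convex
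core, by convexity. The assertion about the accidental cusp follows from (M).

\begin{lemma}
\label{lem:overlap}
Each barrier meets a bounded number of the other barriers.
\end{lemma}

\begin{proof}
Let $p\in W_i\cap W_j$. If $p$ is far from both $p_i$ and $p_j$, then $s_i$ and $s_j$
are related, by (B1) and (M). Otherwise the injectivity radius at $p$ is bounded
below, and then (B1) bounds both distances. In that case $\alpha_{s_i}$ is represented
by a loop of bounded length based at $p_j$. Such loops fall into boundedly many
homotopy classes, since the injectivity radius at $p_j$ is bounded below.
The slopes of the chain are distinct and lie in $[-4,4]$, so
Lemma~\ref{lem:related} bounds the number of indices $i$ in both cases.
\end{proof}

By an equivariant geodesic homotopy, $h_j$ is homotopic, keeping its ends in $P$, to a
copy of $S$ far out in the upper end. Hence, for $p\in X\setminus h_j(S)$, the algebraic
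intersection number of $h_j$ with a ray in $X$ from $p$ to the upper end does not depend
on the ray. We denote it by $\chi_j(p)$. The function $\chi_j$ is locally constant and
vanishes near the upper end. It equals $\pm1$ near the lower end, if there is one.

\begin{proposition}
\label{prop:decay}
Let $\gamma$ represent $\alpha_s$, where $|\phi(s)|\le K$, and let $Z\subset X$ be a
compact connected set which contains the unit neighborhood of $\gamma$.
Let $\Lambda\subset\{1,\dots,n\}$ be a set of indices $j$ such that
$W_j\cap Z=\emptyset$ and $\chi_j\ne0$ on $Z$. Then
\[
|\dot\phi(s)|\le C\bigl(\|\zeta_\gamma\|+l(s)\bigr)
\exp\Bigl(-\kappa\sum_{j\in\Lambda}w(s_j)\Bigr).
\]
\end{proposition}

\begin{proof}
If $\Lambda$ is empty, this is Lemma~\ref{lem:basic}(3). Otherwise, by
Lemma~\ref{lem:overlap}, $\Lambda$ can be divided into a bounded number of subsets, each
with pairwise disjoint barriers. Replacing $\Lambda$ by the subset on which the sum of
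the $w(s_j)$ is largest, and reducing $\kappa$, we may assume that its barriers are
disjoint.

Take a ray in $X$ from $Z$ to the upper end. It meets every one of these barriers.
List $\Lambda$ as $j_1,\dots,j_m$ in the order in which the ray first meets them.
The connected set formed by $Z$, the barriers $W_{j_i}$ with $i<k$, and an initial part
of the ray misses $W_{j_k}$. So $\chi_{j_k}$ is equal to a single nonzero integer on
this set.

Lemma~\ref{lem:test} gives four forms supported in $W_{j_k}$. Three come from the curves
of bounded length in $h_{j_k}(S_0)$, and have bounded norm. The fourth comes from
$\gamma_{j_k}$, and has norm at most $C\sqrt{l_k}$, where $l_k=l(s_{j_k})$.
Among the unit vectors in their span, choose $\zeta_k$ so that
$n_k=\langle\eta,\zeta_k\rangle$ is real and as large as possible.
Similarly, let $\zeta_0$ be a unit multiple of $\zeta_\gamma$ with
\[
n_0=\langle\eta,\zeta_0\rangle=|\dot\phi(s)|/\|\zeta_\gamma\|.
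\]
Regard $v$ as a tangent vector to the cubic at the triple belonging to $j_k$, and put
\[
e_k=|v|+|dx(v)|/\sqrt{l_k}.
\]
By the bounds on the four forms and by Lemma~\ref{lem:basic}(3), respectively,
\begin{equation}
\label{eq:ek}
e_k\le Cn_k\quad\text{and}\quad e_k\le C.
\end{equation}
Put $\sigma_k=(n_0^2+\dots+n_k^2)^{1/2}$.

\medskip
\noindent{\bf Claim.} $\sigma_{k-1}\le C\sqrt{l_k}\,e_k$ {\it for} $1\le k\le m$.

\begin{proof}[Proof of Claim]
Write $h=h_{j_k}$ and $\chi=\chi_{j_k}$, and put $\zeta=\sum_{i<k}n_i\zeta_i$.
The supports of the summands are disjoint, so $\|\zeta\|=\sigma_{k-1}$ and
$\langle\eta,\zeta\rangle=\sigma_{k-1}^2$. By Lemma~\ref{lem:gap}, $\zeta=d\psi$ with
$\|\psi\|\le C\sigma_{k-1}$. The form $\psi$ is closed on $P$ and near $W_{j_k}$.
Thus $h^*\psi$ defines a class $u\in H^1(S;E)$.

This class is parabolic. Indeed, its restriction to a puncture is detected by the
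integral of $\tr(\partial_{z'}\psi)$ over a closed horocycle in $P$. At height $t$, both
the length of the horocycle and the norm of the parallel section $\partial_{z'}$ are
$O(1/t)$. If the integral were nonzero, the integral of $|\psi|^2$ over each such
horocycle would be at least a positive multiple of $t^3$. This is impossible, since
$\psi$ is square integrable.

The three coordinates of $u$ are the periods of $\psi$ on the three curves in $h(S_0)$.
The first is also its period on $\gamma_{j_k}$, because $W_{j_k}$ contains $A_{j_k}$.
Hence
\[
|u|\le C\|\psi\|\quad\text{and}\quad|dx(u)|\le C\sqrt{l_k}\,\|\psi\|.
\]
By Lemma~\ref{lem:pairing}, $|\Theta(v,u)|\le C\sqrt{l_k}\,e_k\,\sigma_{k-1}$.

On the other hand, Stokes' theorem gives
\[
\int_X\chi\,\tr(\eta\wedge\zeta)=\pm\int_Sh^*\tr(\eta\wedge\psi)=\pm\Theta(v,u).
\]
There is no contribution from $\partial P$, where $\eta=0$, or from the upper end,
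where $\chi=0$. To treat the lower end, multiply $\tr(\eta\wedge\psi)$ by compactly
supported cutoff functions which tend to $1$ and whose gradients tend uniformly to $0$.
The error tends to $0$, since $\eta$ and $\psi$ are both square integrable there.
The left side is a nonzero integer multiple of $\sigma_{k-1}^2$, and the claim follows.
\end{proof}

By the claim and the first inequality of \eqref{eq:ek},
\[
\sigma_k^2=\sigma_{k-1}^2+n_k^2\ge(1+c/l_k)\,\sigma_{k-1}^2.
\]
The claim and the second inequality give $\sigma_{m-1}^2\le Cl_m$. Since the lengths
$l_k$ are bounded above, it follows that
\[
n_0^2\le C\prod_{k=1}^m(1+c/l_k)^{-1}
\le C\exp\Bigl(-2\kappa\sum_{j\in\Lambda}w(s_j)\Bigr).
\qedhere
\]
\end{proof}

\section{Proof of Main Theorem~\ref{thm:main}(1)}
\label{sec:holder}

We shall prove that
\begin{equation}
\label{eq:goal}
|\dot f(\tau)|\le C(\im\tau)^\kappa\qquad(\tau\in D).
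\end{equation}
For the Riley and Maskit slices, $D$ covers a neighborhood of the boundary of the unit
disk. For a Bers slice, such a neighborhood is covered by $D$ and its image under
$\tau\mapsto-1/\tau$, and the estimate on the latter is \eqref{eq:goal} for another
marking. So \eqref{eq:goal} shows that the derivative of the Riemann map at $z$ is
$O((1-|z|)^{\kappa-1})$. By the theorem of Hardy and Littlewood, the Riemann map is then
H\"older continuous.

It remains to find curves to which Proposition~\ref{prop:decay} applies. For the Riley
slice we argue locally: by compactness, it is enough to prove \eqref{eq:goal} near each
$\lambda\in[-1,1]$, with constants depending on $\lambda$. Thus there are three cases.

\medskip
\noindent{\bf Case 1.} The Maskit slice and the Bers slices.
\medskip

For the Maskit slice, $|\dot f|=|\dot\phi(0)|$. For a Bers slice, the holonomy map is an
immersion of the line of quadratic differentials \cite{Kra}, and $\overline U$ is compact.
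Hence $|\dot f|\le C\max|\dot\phi(s)|$, where $s$ runs over $0$, $1/2$ and $1$.
Let $s$ be one of these slopes, with $s=0$ in the Maskit case. Take the chain of
Lemma~\ref{lem:chain}(1), and enlarge $K_0$ so that it bounds $|\phi(s)|$.

Let $V$ be the set of points on the lower side of the convex core at distance more than
$R$ from it, together with a small neighborhood of the accidental cusp in the Maskit case.
By (B2), we can fix $R$ and the size of this neighborhood so that $V$ misses all the
barriers. A point of $V\cap X$ is joined to the lower end within $V\cap X$, by moving away
from the convex core or into the accidental cusp. So every $\chi_j$ equals $\pm1$ there.

We can represent $\alpha_s$ by a curve $\gamma$ of bounded length whose unit neighborhood
lies in $V$, and along which the injectivity radius is bounded below. For a Bers slice,
the surface at distance $R+2$ below the convex core is uniformly bi-Lipschitz to the fixed
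lower conformal boundary \cite{EM}. We take the image of a fixed curve on it, and use (M).
For the Maskit slice, the lower boundary of the convex core consists of two totally
geodesic thrice-punctured spheres. Their relative position in the accidental cusp is a
translation determined by $f(\tau)$, which is bounded on $D$. We take a fixed arc at
distance $R+2$ below each sphere, and join the two arcs at a fixed depth in the cusp.

Enlarge $t_0$ so that the closed unit neighborhood $Z$ of $\gamma$ lies in $X$.
By Lemma~\ref{lem:test}(1), Proposition~\ref{prop:decay} with $\Lambda=\{1,\dots,n\}$, and
Lemma~\ref{lem:chain}(2), we obtain $|\dot\phi(s)|\le C(\im\tau)^\kappa$.

\medskip
\noindent{\bf Case 2.} The Riley slice, near an irrational number $\lambda$.
\medskip

Take the chain of Lemma~\ref{lem:chain}(1), and normalize $\Gamma$ as $G_{f(\tau)}$.
Let $\gamma$ be a loop which represents $\alpha_0$, is based at the image of
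$(0,1)\in\HH^3$, and is given by a fixed word in $a$ and $b$. Since $f$ is bounded on $D$,
we may take $\gamma$ of bounded length, and the injectivity radius along it is bounded
below by (M). Let $Z$ be the union of its closed unit neighborhood and the image of the
vertical segment from $(0,1)$ to $o=(0,t_0)$. For large $t_0$ we have $Z\subset X$.

Suppose that $W_j$ misses $Z$. Two punctures of $S$ go to the cusp at $\infty$. They are
interchanged by the half-turn $z\mapsto-z$, which belongs to $\rho(\pi_1(O))$.
By equivariance, $h_j$ meets the boundary of this component of $P$ in two circles
$\{\im z=\pm y_j\}$. Here $y_j\ne0$, because $W_j$ misses the image of $o$.
The ray $\{(iy,t_0)\mid y\ge0\}$ goes to the upper end and crosses exactly one of these
circles. Hence $\chi_j=\pm1$ on $Z$.

We next bound the total weight of the other barriers. As $\tau\to\lambda$, the
representations of the free group $F(a,b)$ converge without acquiring new parabolics, by
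Theorem~\ref{thm:boundary}. Such convergence of discrete faithful representations is also
geometric. This is the strong convergence theorem, which follows from \cite{AC,Evans} and
the tameness theorem (see \cite{Canary}). Consequently, for each $L$, there is a finite
subset of $F(a,b)$ which contains every element moving $o$ by at most $L$, for all $\tau$
near $\lambda$.

If $W_j$ meets $Z$, then by (B1) a conjugate of $\alpha_{s_j}$ lies in such a finite set.
By Lemma~\ref{lem:related}, $s_j$ then belongs to a fixed finite set of slopes. Their loops
are loxodromic in $G_{f(\lambda)}$, so their lengths are bounded below near $\lambda$.
Thus the sum of $w(s_j)$ over the barriers which meet $Z$ is bounded.

Apply Proposition~\ref{prop:decay} to the remaining barriers. By Lemma~\ref{lem:chain}(2),
we obtain $|\dot\phi(0)|\le C(\im\tau)^\kappa$. Since $f=\pm\phi(0)^2$, this gives
\eqref{eq:goal} near $\lambda$.

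\medskip
\noindent{\bf Case 3.} The Riley slice, near a rational number $s$.
\medskip

Here the convergence need not be geometric, and we use the short geodesic of slope $s$ as
the curve $\gamma$.

\begin{lemma}
\label{lem:cusp}
$|\dot f|\le C|\dot\phi(s)|$ for $\tau$ near $s$.
\end{lemma}

\begin{proof}
Near $f(s)$, the value $\phi(s)$ is a holomorphic function of $\omega$. We must show that
its derivative at $f(s)$ is nonzero (cf.\ \cite{Miyachi}). Suppose that it vanishes.
Then the nonzero cohomology class $d/d\omega$ of the group $G_{f(s)}$ is trivial on every
parabolic subgroup. It is therefore trivial on the stabilizer of each component of the
domain of discontinuity, since a thrice-punctured sphere has no nonzero parabolic class.
So the construction in Lemma~\ref{lem:eta} applies with $j$ locally constant, if every cusp
is treated as the accidental cusp was treated there. It yields a representative which is
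square integrable on the whole manifold. By Lemma~\ref{lem:gap} the class is zero, a
contradiction.
\end{proof}

Put $s_1=s$, and fix a neighbor $s_0\in[-4,4]$ of $s$. Take $K\ge K_0$ which bounds
$|\phi(s_0)|$ and $|\phi(s_1)|$ on $D$. If $s_*=s$, then $(s_0,s_1)$ is a $K$-chain.
Otherwise join $s$ to $s_*$ by a simple path on which $|\phi|\le K$. Let $s_2$ be the last
neighbor of $s$ on this path, and let $s_3,\dots,s_n$ be the vertices after it.
These lie between $s_2$ and an adjacent neighbor of $s$. As $\tau\to s$, we have
$s_*\to s$ by \eqref{eq:shortest}. Hence $k_1\to\infty$, and $s_2,\dots,s_n$ all tend to
$s$. In particular, for $\tau$ near $s$ we have a $K$-chain in which no $s_j$ with $j\ge2$
is related to $s$.

Put $\gamma=\gamma_1$, and let $Z$ be its closed unit neighborhood. As $\tau\to s$, we have
$\phi(s)\to\pm2$, so the injectivity radius tends to $0$ on $Z$. By (B1) and (M), $Z$ misses
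$W_j$ for all $j\ge2$ when $\tau$ is near $s$.

\begin{lemma}
\label{lem:winding}
If $\tau$ is near $s$, then $\chi_j\ne0$ on $Z$ for $2\le j\le n$.
\end{lemma}

\begin{proof}
The marking used for $h_1$ is fixed. By geodesic coning, $h_1$ therefore extends to a map
of the compact tangle exterior which has bounded diameter and takes the two boundary annuli
into $\overline P$. Up to sign, $\chi_1$ is the local degree of this extension. Since
$\gamma$ is far from $p_1$, we have $\chi_1=0$ on $\gamma$.

We now compare $h_j$ and $h_{j+1}$. Use the marking in which $h_j$ is uniformly Lipschitz on
$S_0$. Let $A$ be a fixed annulus about $\alpha_{s_j}$ in this marking, and let $\theta$ be
the Dehn twist supported in $A$. A Dehn twist of $S$ moves the neighbors of $s_j$ by two
steps. So, after reparametrizing $h_{j+1}$ by an isotopy, we may write
$h_{j+1}=h'\circ\theta^m$, where $h'$ is uniformly Lipschitz on $S_0$ and
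$|m|\ge(k_j-1)/2$. Let $H$ be the equivariant geodesic homotopy from $h_j$ to $h_{j+1}$.
Up to sign, $\chi_{j+1}-\chi_j$ is the local degree of $H$.

Displacement functions are convex. So each point on the track of $S\setminus A$ is moved a
bounded distance by a parabolic element, and each point on the track of $A$ is moved a
bounded distance by a conjugate of $\rho(\alpha_{s_j})$. By (M), $H$ misses $\gamma$ if
$j\ge2$. Thus $\chi_2=\dots=\chi_n$ on $\gamma$.

Let $j=1$, and put $g=\rho(\alpha_s)$. By the same argument, only the track of $A$ can meet
$\gamma$. Moreover, its lift $A\times[0,1]\to\HH^3/\langle g\rangle$ meets the preimage of
$\gamma$ only in the core geodesic. This lift induces an isomorphism of fundamental groups.
Its degree over the core is therefore, up to sign, the winding number about the axis of $g$
of the image of a meridian $\partial(\delta\times[0,1])$, where $\delta$ is a fixed arc
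across $A$.

The image of the meridian has four sides. The side $h_1(\delta)$ has bounded length.
So do the tracks of the two ends of $\delta$, because the points moved a bounded distance by
two given noncommuting parabolics of a discrete group form a set of bounded diameter.
The fourth side, $h'(\theta^m\delta)$, is homotopic within $h'(A)$ to an arc of bounded
length followed by $m$ turns around a boundary curve. All these paths lie at distance
$r+O(1)$ from the axis, where $r\to\infty$ as $\tau\to s$.

Let $u$ and $\vartheta$ be the coordinates along and around the axis. On each of the arcs of
bounded length, $u+i\vartheta$ changes by $O(e^{-r})$. On one turn it changes by a complex
length $\ell$ of $g$. We have $|\ell|\ge ce^{-r}$, since the injectivity radius on $h_1(S_0)$
is bounded below. The total change is therefore $m\ell+O(e^{-r})$, which is nonzero when
$k_1$ is large. So the winding number is nonzero, and $\chi_2\ne\chi_1=0$ on $\gamma$.
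\end{proof}

Apply Proposition~\ref{prop:decay} with $\Lambda=\{2,\dots,n\}$, which may be empty.
By Lemma~\ref{lem:test}(2), we obtain
\[
|\dot\phi(s)|\le C\sqrt{l(s_1)}\,\exp\Bigl(-\kappa\sum_{j=2}^nw(s_j)\Bigr)
\le C\exp\Bigl(-\kappa\sum_{j=1}^nw(s_j)\Bigr),
\]
where we have taken $\kappa\le1/2$. Lemmas~\ref{lem:chain}(2) and \ref{lem:cusp} now give
\eqref{eq:goal} near $s$. All three cases are settled, and
Main Theorem~\ref{thm:main}(1) follows.
\qed

\section{Proof of Main Theorem~\ref{thm:main}(2) and (3)}
\label{sec:dimension}

Jones and Makarov \cite{JM} proved that the boundary of a bounded simply connected H\"older
domain in the plane has upper Minkowski dimension less than $2$. Jones and Smirnov \cite{JS}
proved that it is conformally removable: a homeomorphism of the sphere which is conformal off
this boundary is a M\"obius transformation. In the Maskit and Bers cases, $U$ is bounded.
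In the Riley case it becomes bounded under $\omega\mapsto1/\omega$, by
Lemma~\ref{lem:basic}(1). Hence (2) follows from (1).

For (3), suppose that $G_\omega$ is discrete and $\omega\notin\Riley$. If $a$ and $b$ generate
it freely, then $\omega\in\partial\Riley$ by Theorem~\ref{thm:boundary}. Otherwise some
nontrivial reduced word in $a$ and $b$ is equal to the identity. This is a polynomial condition
on $\omega$ which fails on $\Riley$, so it has finitely many solutions for each word.
The set in (3) is thus the union of $\partial\Riley$ and a countable set, and its Hausdorff
dimension is less than $2$ by (2).
\qed

\end{document}
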